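\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{cor}[mydef]{Corollary}
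\newtheorem{rk}[mydef]{Remark}

\title{Dispersive shocks without integrability: the Vlasov limit of the Benjamin-Ono equation with rotation, current and forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the small-dispersion Benjamin-Ono equation on the torus with perturbations of size one that destroy its conservation laws: rotation, a variable current and an external force. For every bounded initial datum, we prove that the weak zero-dispersion limit exists for all times and is given by a nonlinear Vlasov equation. For the rotation-modified Benjamin-Ono equation, this is the Vlasov-Poisson system. When the datum has bounded variation, we also prove that the oscillations formed after breaking are, near almost every point, multi-phase waves whose parameters are given by the Vlasov solution. This justifies Whitham's modulation theory past wave breaking, up to the values of the phases, for equations with no known integrable structure. The proof localizes Gassot's trace formula in the spectral variable.
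\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the behavior as $\e\to0$ of the real solutions on $\T=\R/2\pi\Z$ of
\begin{equation}\tag{pBO-$\e$}\label{eq:pbo}
\partial_tu=\partial_x\big(\e|D|u-u^2-cu\big)+F[u],\qquad F[u]:=K*u+F_0 .
\end{equation}
Here $D=-i\partial_x$, the functions $c(t,x)$ and $F_0(t,x)$ are real and smooth, and the kernel $K$ is a real function of bounded variation on $\T$. They do not depend on $\e$ and need not be small. The measure $\mathrm{d}x$ on $\T$ is always normalized to have mass one.

When $c=K=F_0=0$, this is the Benjamin-Ono equation for internal waves in a deep fluid. The coefficient $c$ models a variable current. The term $F_0$ models topography, as in the theory of the morning glory~\cite{PS}. The choice $K(x)=\gamma(\pi-x)$ on $(0,2\pi)$ gives $K*u=\gamma\partial_x^{-1}u$ for $u$ of mean zero, which is the Coriolis term of the rotation-modified Benjamin-Ono equation~\cite{Grimshaw,EL}. With these terms, the Lax eigenvalues of the Benjamin-Ono equation are no longer conserved, and no Lax pair, Birkhoff map or solution formula is known. This is the sense in which we call~\eqref{eq:pbo} non-integrable.

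For $\e=0$, steep solutions break in finite time. For small $\e>0$, one expects a dispersive shock to form instead, made of modulated waves of wavelength $\e$. Proving this for a non-integrable equation, or merely proving that a weak limit exists after breaking, is a long-standing problem. We solve it for~\eqref{eq:pbo}.

\subsection{Zero-dispersion limit}

The limit is obtained by letting the region below the graph of $u_0$ evolve in the cylinder $\T\times\R$, under the force that it creates.

\begin{mydef}[Vlasov solution]\label{def:vlasov}
Let $u_0\in L^\infty(\T)$ be real. Let $u$ be real, bounded on $[0,T]\times\T$ for every $T$, and weakly continuous in time with values in $L^2(\T)$. Then $F[u]$ is continuous, and Lipschitz in $x$, so that
\begin{equation}\label{eq:char}
\dot X=2V+c(t,X),\qquad \dot V=F[u](t,X)-V\partial_xc(t,X)
\end{equation}
defines a flow $\Phi_t$ on $\T\times\R$, which is locally bi-Lipschitz and preserves area. Set $\cD_t:=\Phi_t(\{(x,v)\mid v<u_0(x)\})$. We call $u$ a Vlasov solution with datum $u_0$ if, for every $t\geq0$ and almost every $x$,
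\begin{equation}\label{eq:moment}
u(t,x)=\int_\R\big(\un_{\cD_t}(x,v)-\un_{v<0}\big)\dd v .
\end{equation}
\end{mydef}

In other words, $f=\un_{\cD_t}$ solves
\begin{equation}\label{eq:vlasov}
\partial_tf+(2v+c)\,\partial_xf+\big(F[u]-v\,\partial_xc\big)\,\partial_vf=0,\qquad u=\int_\R(f-\un_{v<0})\dd v .
\end{equation}
For the rotation-modified equation, we have $c=0$ and $\partial_xF[u]=\gamma u$. Then~\eqref{eq:vlasov} is the Vlasov-Poisson system with a waterbag datum.

\begin{thm}[Zero-dispersion limit]\label{thm:main}
Let $u_0\in L^\infty(\T)$ be real. There is a unique Vlasov solution $u$ with datum $u_0$. Let $u_0^\e$ be smooth real functions, bounded in $L^\infty(\T)$, such that $u_0^\e\to u_0$ in $L^2(\T)$. Then the solution $u^\e$ of~\eqref{eq:pbo} with datum $u_0^\e$ is global, and the following holds as $\e\to0$.
\begin{enumerate}
\item We have $u^\e(t)\rightharpoonup u(t)$ in $L^2(\T)$, uniformly on bounded time intervals.
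\item For every $t\geq0$, in the sense of measures on $\T$,
\[
u^\e(t)^2\rightharpoonup\int_\R2v\big(\un_{\cD_t}-\un_{v<0}\big)\dd v .
\]
\item The convergence of $u^\e(t)$ is strong in $L^2(\T)$ if and only if $\cD_t$ is the region below a graph, up to a null set.
\end{enumerate}
\end{thm}

\begin{rk}[Choice of the data]
If $u_0$ is smooth, one may take $u_0^\e=u_0$. By a diagonal argument, the theorem also holds for solutions with the rough datum $u_0$ itself, whenever these are limits in $C([0,T],L^2)$ of the solutions with mollified data. For $c=F_0=0$, such solutions are constructed in~\cite{GL}.
\end{rk}

\begin{rk}[Breaking does occur]
Suppose that $|u_0|\leq1$, $u_0(0)=1$ and $u_0(\delta)=-1$. The abscissas of the two corresponding characteristics differ by $\delta-4t+O(t^2+\delta t)$. For small $\delta$, the graph has therefore overturned by the time $t=\delta$.
\end{rk}

\paragraph{Zero-dispersion limit for integrable equations}
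The weak limit for the KdV equation was found by Lax and Levermore~\cite{LL}, and the oscillations were described by Deift, Venakides and Zhou~\cite{DVZ}. For the Benjamin-Ono equation, Miller and Xu~\cite{MX} on the line and Gassot~\cite{Gassot,Gassot2} on the torus treated single-bump data. They identified the limit as the alternating sum of the branches of the multivalued Burgers solution. G\'erard's explicit formula~\cite{GerardFormula} then gave access to general data, on the line~\cite{GerardZD,Chen} and on the torus~\cite{Maehlen}. In particular, the first point of Theorem~\ref{thm:main} for $c=K=F_0=0$ is due to M\ae hlen~\cite{Maehlen}, who writes the limit in the kinetic form of Brenier~\cite{Brenier}. The Benjamin-Ono hierarchy is treated in~\cite{GH}, and soliton ensembles for the intermediate long wave equation in~\cite{Mitchell}; see also the survey~\cite{GGM}. All these works start from a formula for the solution at time $t$ in terms of the datum.

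\paragraph{Dispersive shocks for non-integrable equations}
Without integrability, dispersive shocks are studied by assuming that Whitham's theory applies. This is the case in the method of El~\cite{El}, in the theory of perturbed integrable equations~\cite{Kamchatnov}, and for the forced Benjamin-Ono equation~\cite{PS}. The lack of proofs is discussed in~\cite{BMR} and in the introduction of~\cite{BGGM}. We know of no earlier theorem that identifies the zero-dispersion limit of a non-integrable equation after the dispersive shock has developed.

\paragraph{Kinetic theory of Calogero particles}
The closest idea that we know in the physics literature is due to Bulchandani, Kulkarni, Moore and Cao~\cite{BKMC}. They describe the Calogero particle system by quasiparticles attached to the eigenvectors of its Lax matrix, and obtain a free-streaming kinetic equation. They observe numerically that this description remains accurate in traps that break integrability. The measure~\eqref{eq:deff} below is an analogue of their phase-space density.

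\subsection{Structure of the oscillations}

Assume now that $u_0$ has bounded variation. Its graph, completed by vertical segments at the jumps, has finite length, and so does its image by $\Phi_t$. Almost every vertical line meets this image at finitely many points. Hence, for every $t$ and almost every $x$, the section of $\cD_t$ above $x$ is equal, up to a finite set, to
\begin{equation}\label{eq:bands}
(-\infty,R_0)\cup(R_1,R_2)\cup\dots\cup(R_{2J-1},R_{2J}),\qquad R_0<R_1<\dots<R_{2J},
\end{equation}
where $J\geq0$ and $R=(R_0,\dots,R_{2J})$ depend on $(t,x)$. Formula~\eqref{eq:moment} becomes $u=\sum_n(-1)^nR_n$. On an open set where $J$ is constant and $R$ is of class $C^1$, equation~\eqref{eq:vlasov} reduces to the modulation system
\begin{equation}\label{eq:whitham}
\partial_tR_n+\partial_x(R_n^2+cR_n)=F[u],\qquad 0\leq n\leq 2J .
\end{equation}

\begin{mydef}[Multi-phase wave]\label{def:wave}
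Given $R_0<\dots<R_{2J}$, define $p_0,\dots,p_J>0$ and $r_1,\dots,r_J>0$ by
\begin{equation}\label{eq:HR}
\cH_R(z):=\frac{\prod_{j=1}^J(z-R_{2j-1})}{\prod_{l=0}^J(z-R_{2l})}=\sum_{l=0}^J\frac{p_l}{z-R_{2l}},\qquad r_j:=-\cH_R'(R_{2j-1}).
\end{equation}
The wave numbers are $\kappa_j:=R_{2j}-R_{2j-1}$. For $\theta\in\T^J$, we set
\[
N_{lj}(\theta):=\sqrt{\frac{p_l}{r_j}}\,\frac{e^{i\theta_j}}{R_{2j-1}-R_{2l}},\qquad 1\leq l,j\leq J,
\]
\[
U(R;\theta):=\sum_{n=0}^{2J}(-1)^nR_n-2\Im\,\kappa\cdot\nabla_\theta\log\det(\Id-N(\theta)).
\]
\end{mydef}

The determinant does not vanish, by Lemma~\ref{lem:wave}. The functions $y\mapsto U(R;\theta+\kappa y)$ are the profiles of the $J$-phase solutions of the Benjamin-Ono equation, in the form given by Dobrokhotov and Krichever~\cite{DK}. For $J=0$ we have $U=R_0$, and for $J=1$,
\[
U=R_0+(R_2-R_1)\frac{1-\varrho^2}{1+\varrho^2+2\varrho\cos\theta},\qquad\varrho^2=\frac{R_1-R_0}{R_2-R_0}.
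\]

\begin{thm}[Multi-phase structure of the dispersive shock]\label{thm:waves}
In the setting of Theorem~\ref{thm:main}, assume that $u_0$ has bounded variation. Then for every $t\geq0$ and $Y>0$,
\[
\lim_{\e\to0}\int_\T\ \min_{\theta\in\T^{J(t,x)}}\int_{-Y}^Y\big|u^\e(t,x+\e y)-U\big(R(t,x);\theta+\kappa(t,x)y\big)\big|\dd y\dd x=0 .
\]
\end{thm}

\begin{cor}[Young measure]\label{cor:young}
Under the same assumptions, let $A_t$ be the set of $x$ at which $\kappa_1,\dots,\kappa_J$ are rationally independent. It contains the set where $J\leq1$. For every bounded Lipschitz function $\Psi$, the functions $\Psi(u^\e(t))$ converge weakly in $L^2(A_t)$ to the average of $\Psi(U(R(t,x);\theta))$ over $\theta\in\T^J$.
\end{cor}

\begin{rk}[Scope]
No genericity assumption is made, and the number of phases is arbitrary. On the other hand, we do not determine the phases $\theta$ and we give no rate. In the integrable case with rational data on the line, both are obtained by Blackstone, Gassot, G\'erard and Miller~\cite{BGGM}. Our method does not cover damping, or a change of the flux $u^2$.
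\end{rk}

\subsection{Strategy of proof}

The starting point is the idea of Gassot~\cite{Gassot}. She writes $\widehat u(k)=\e\Tr(\mathbf M^k)$, where $\mathbf M$ represents the shift in the eigenbasis $(\varphi_n)$ of the Lax operator. This matrix is concentrated near the diagonal, and its entries near the index $n$ rotate at a speed close to $2\lambda_n$, where $\lambda_n$ is the $n$-th eigenvalue. Each eigenvalue thus carries a mass $\e$, which travels at velocity $-2\lambda_n$.

For~\eqref{eq:pbo}, the eigenvalues move and we cannot follow the matrix entries. We insert instead a function of the Lax operator in the trace. This amounts to studying the positive measure
\begin{equation}\label{eq:deff}
f^\e:=\e\sum_{n\geq0}|\varphi_n(x)|^2\dd x\otimes\delta_{-\lambda_n}(\mathrm{d}v)\qquad\text{on }\T\times\R .
\end{equation}
Since the shift almost commutes with the Lax operator, $f^\e$ solves the transport equation in~\eqref{eq:vlasov} up to an error $O(\e)$, in a weak sense. A localized trace formula shows that any limit $f$ satisfies $0\leq f\leq1$ and determines the weak limit of $u^\e$. This closes the equation.

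The Vlasov flow keeps $f$ equal to $0$ or $1$, and these extreme values are rigid. They force a local Stieltjes transform to be rational, so that $u^\e$ is described by $J+1$ functions. The absence of spectrum on both sides of each bounded interval in~\eqref{eq:bands} then gives $J$ linear relations between these functions. Solving them yields Definition~\ref{def:wave}.

\subsection{Plan of the paper}

Section~\ref{sec:static} contains the localized trace formula and the properties of the limits of $f^\e$ at a fixed time. The Vlasov equation is derived in Section~\ref{sec:dynamics}, where we prove Theorem~\ref{thm:main}. Section~\ref{sec:waves} is devoted to Theorem~\ref{thm:waves}.

\section{Local distribution of the Lax eigenvalues}\label{sec:static}

\subsection{The Lax operator}

Let $\Pi$ be the orthogonal projector from $L^2(\T)$ onto the space $L^2_+$ of functions with nonnegative frequencies. The scalar product $\langle\cdot|\cdot\rangle$ is linear in its first argument. We write $T_\phi h=\Pi(\phi h)$ and $S=T_{e^{ix}}$. Then $S^*T_\phi S=T_\phi$ and $SS^*=\Id-\langle\cdot|1\rangle1$. Moreover, $T_\phi T_\psi=T_{\phi\psi}$ if $\overline\phi$ or $\psi$ belongs to $L^2_+$.

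For a smooth real function $u^\e$ and $0<\e\leq1$, the Lax operator is
\[
L:=\e D-T_{u^\e}\quad\text{on }L^2_+ .
\]
It is self-adjoint, with eigenvalues $\lambda_0\leq\lambda_1\leq\cdots$ and an orthonormal basis of smooth eigenfunctions $\varphi_n$. We have $L1=-\Pi u^\e$ and
\begin{equation}\label{eq:shift}
S^*LS=L+\e,\qquad\text{hence}\qquad[S^*,L]=\e S^*-\langle\cdot|1\rangle S^*\Pi u^\e .
\end{equation}
By the min-max principle, $\lambda_{n+1}\geq\lambda_n+\e$; see~\cite{GK}. Therefore the measure~\eqref{eq:deff} satisfies
\begin{equation}\label{eq:mass}
f^\e(\T\times I)\leq|I|+\e\qquad\text{for every interval }I .
\end{equation}

\begin{mydef}[Admissible sequence]
A sequence $(u^\e)$ of smooth real functions, with $\e\to0$, is admissible with limit $(u,f)$ if there is $M>0$ such that $\|u^\e\|_{L^2}\leq M$ and $L\geq-M$, if $u^\e\rightharpoonup u$ in $L^2$, and if $f^\e\to f$ against compactly supported continuous functions.
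\end{mydef}

The measures are then supported in $\{v\leq M\}$. By~\eqref{eq:mass}, the convergence extends to continuous functions on this set that are $O(v^{-2})$ at $-\infty$.

For $z$ in $\Omega:=\C\setminus(-\infty,M]$, we set
\[
G(z):=(L+z)^{-1},\qquad m^\e(z):=G(z)1,\qquad\beta^\e(z):=\langle m^\e(z)|1\rangle .
\]
These objects, or close variants, are central in~\cite{GK,KLV}. The function $\beta^\e$ is the Stieltjes transform $\int(z-v)^{-1}\dd\sigma(v)$ of a probability measure on $(-\infty,M]$, so it does not vanish on $\Omega$. For a function $h$ of $z$ and possibly other variables, we write $h^\#(z):=\overline{h(\bar z)}$.

We will use the Helffer-Sj\"ostrand formula. Fix a smooth cutoff $\tau$ equal to $1$ near $0$. For $g\in C_c^\infty(\R)$, let $\tilde g(z):=\tau(\Im z)\sum_{j\leq5}g^{(j)}(\Re z)(i\Im z)^j/j!$. Then $\bar\partial\tilde g=O(|\Im z|^5)$, and if $h$ is meromorphic on $\C$ with simple real poles,
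\begin{equation}\label{eq:HS}
-\frac1\pi\int_\C\bar\partial\tilde g(z)\,h(z)\dd^2z=\sum_{v}g(v)\operatorname{Res}_vh .
\end{equation}

\subsection{A localized trace formula}

\begin{lem}[Localized trace formula]\label{lem:trace}
Assume that $L\geq-M$. For $z\in\Omega$, we have
\begin{equation}\label{eq:schur}
G(z)-SG(z+\e)S^*=\frac{\langle\cdot|m^\e(\bar z)\rangle}{\beta^\e(z)}\,m^\e(z),
\end{equation}
and for every continuous function $\phi$ on $\T$,
\begin{equation}\label{eq:trace}
\int\frac{\phi(x)\dd f^\e}{(z-v)(z+\e-v)}=\e\Tr\big(G(z)G(z+\e)T_\phi\big)=\int_\T\phi\,\frac{m^\e(z)\,m^{\e\#}(z)}{\beta^\e(z)}\dd x .
\end{equation}
\end{lem}

\begin{proof}
For $h\in L^2_+$, the function $G(z)h-\langle h|m^\e(\bar z)\rangle m^\e(z)/\beta^\e(z)$ is orthogonal to $1$, so it can be written $Sg$. Applying $S^*(L+z)$ and using~\eqref{eq:shift}, we get $(L+\e+z)g=S^*h$. This is~\eqref{eq:schur}.

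The first equality in~\eqref{eq:trace} is the definition of $f^\e$. For the second one, we differentiate~\eqref{eq:schur} in $z$, which makes each term trace class. We multiply by $T_\phi$ and take the trace. As $S^*T_\phi S=T_\phi$, the derivative of the right-hand side of~\eqref{eq:trace} is $\Tr((G(z+\e)^2-G(z)^2)T_\phi)$, which is also the derivative of the middle term. Both terms tend to $0$ as $z\to+\infty$, because $\|m^\e(z)\|^2\leq\beta^\e(z)/(z-M)$.
\end{proof}

\begin{rk}
As $z\to+\infty$, we have $m^\e m^{\e\#}/\beta^\e=z^{-1}+u^\e z^{-2}+o(z^{-2})$. With $\phi=e^{-ikx}$ and $k\geq1$, this gives $\widehat{u^\e}(k)=\lim\e\Tr(z^2G(z)G(z+\e)S^{*k})$, which is a regularized form of the trace formula of~\cite{Gassot}.
\end{rk}

\subsection{Properties of the limit distribution}

The next proposition is a local version of the Markov-Krein correspondence. The global version was applied to this Lax operator by Moll~\cite{Moll}.

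\begin{prop}[Limit distribution]\label{prop:static}
Let $(u^\e)$ be admissible with limit $(u,f)$.
\begin{enumerate}
\item The measure $f$ has a density satisfying $0\leq f\leq1$. With $\chi:=f-\un_{v<0}$, the function $(1+|v|)\chi$ is integrable, and $u=\int_\R\chi\dd v$.
\item Let $q:=\int_\R2v\chi\dd v$. Every weak limit point $\mu$ of the measures $(u^\e)^2\dd x$ satisfies $\mu\geq q\dd x$. Moreover,
\begin{equation}\label{eq:variance}
q-u^2=2\int_\R|v-u|\,|f-\un_{v<u}|\dd v .
\end{equation}
\item Assume that $f=1$ for $v<-M$. Let $\chi_-:=(\Id-\Pi)\chi$, where $\Pi$ acts in $x$, and
\begin{equation}\label{eq:Hb}
\cH(z,x):=\frac1z\exp\int\frac{\chi(x,v)}{z-v}\dd v,\qquad b(z,x):=\exp\Big(-\int\frac{\chi_-(x,v)}{z-v}\dd v\Big).
\end{equation}
Then $\beta:=b\,b^\#\cH$ is independent of $x$, and $\beta^\e\to\beta$ on $\Omega$. For $z,z'\in\Omega$, in the sense of measures on $\T$,
\begin{equation}\label{eq:gram}
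m^\e(z)\,m^{\e\#}(z')\rightharpoonup b(z)\,b^\#(z')\,\frac{\cH(z')-\cH(z)}{z-z'} .
\end{equation}
Finally, the spectral measure $\sigma_0^\e$ of $-L$ at the vector $1$ converges weakly to a probability measure $\sigma_0$ on $[-M,M]$, whose second moment is $\frac12\int q+\frac12(\int u)^2$.
\end{enumerate}
\end{prop}

Here and below, difference quotients are extended by continuity to $z=z'$.

\begin{proof}
We may pass to subsequences. We identify the elements of $L^2_+$ with their holomorphic extensions to the unit disc $\D$. By Montel's theorem, we may assume that $m^\e(z)\rightharpoonup a(z)$ in $L^2_+$ for every $z$, and that $m^\e(z,\zeta)\to a(z,\zeta)$ locally uniformly on $\Omega\times\D$. In this proof, $\beta(z)$ denotes $a(z,0)=\lim\beta^\e(z)$.

For $\zeta\in\D$, let $e_\zeta:=(1-\bar\zeta e^{ix})^{-1}$, so that $\langle h|e_\zeta\rangle=h(\zeta)$ for $h\in L^2_+$. We denote by $\cP_\zeta$ the integration in $x$ against the Poisson kernel
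\[
|e_\zeta|^2/\|e_\zeta\|^2=e_\zeta+\overline{e_\zeta}-1 .
\]
Error terms may depend on $z$, $z'$ and $\zeta$.

\paragraph{Spectral measures}
Let $\sigma^\e_\zeta$ be the spectral measure of $-L$ at $e_\zeta/\|e_\zeta\|$. Write $u^\e=\cP_\zeta u^\e+H+\overline H$, with $H\in L^2_+$ and $H(\zeta)=0$. Then $T_{u^\e}e_\zeta=(\cP_\zeta u^\e+H)e_\zeta$ and $\cP_\zeta((u^\e)^2)=(\cP_\zeta u^\e)^2+2\cP_\zeta(|H|^2)$. Hence
\begin{equation}\label{eq:moments}
\int v\dd\sigma^\e_\zeta=\cP_\zeta u^\e+O(\e),\qquad2\int v^2\dd\sigma^\e_\zeta=\cP_\zeta\big((u^\e)^2\big)+(\cP_\zeta u^\e)^2+O(\e).
\end{equation}
In particular, the second moments are bounded.

We apply~\eqref{eq:schur} to $e_\zeta$. We have $S^*e_\zeta=\bar\zeta e_\zeta$ and $G(z+\e)=G(z)+O(\e)$, and $(\Id-\bar\zeta S)^{-1}$ is the multiplication by $e_\zeta$. Therefore
\begin{equation}\label{eq:coherent}
G(z)e_\zeta=\frac{m^{\e\#}(z,\zeta)}{\beta^\e(z)}\,e_\zeta\,m^\e(z)+O(\e)\quad\text{in }L^2 .
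\end{equation}
The measures $\sigma_0^\e$ are tight, so $\beta$ is the Stieltjes transform of a probability measure and does not vanish. We take the scalar product of~\eqref{eq:coherent} with $e_\zeta$. It follows that $\sigma^\e_\zeta$ converges weakly to a probability measure $\sigma_\zeta$ on $(-\infty,M]$, with
\begin{equation}\label{eq:defH}
\cH(z,\zeta):=\int\frac{\mathrm{d}\sigma_\zeta(v)}{z-v}=\frac{a(z,\zeta)\,a^\#(z,\zeta)}{\beta(z)} .
\end{equation}
In particular, $a$ does not vanish. By~\eqref{eq:moments}, the first two moments of $\sigma_\zeta$ satisfy
\begin{equation}\label{eq:fatou}
s_1=\cP_\zeta u,\qquad 2s_2-s_1^2\leq\liminf\cP_\zeta\big((u^\e)^2\big).
\end{equation}

\paragraph{Limits of products}
We now write~\eqref{eq:coherent} at $\bar z'$ and take the scalar product with $m^\e(z)$. Since $G(z')m^\e(z)=(m^\e(z')-m^\e(z))/(z-z')$, we find
\begin{equation}\label{eq:half}
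\langle m^\e(z)m^{\e\#}(z')|e_\zeta\rangle\longrightarrow\Lambda(z,z',\zeta):=\frac{\beta(z')}{z-z'}\Big(1-\frac{a(z,\zeta)}{a(z',\zeta)}\Big).
\end{equation}
The Poisson integral of this product tends to $\Lambda(z,z',\zeta)+\overline{\Lambda(\bar z',\bar z,\zeta)}-\Lambda(z,z',0)$. In view of~\eqref{eq:defH}, this reads
\begin{equation}\label{eq:full}
\cP_\zeta\big(m^\e(z)m^{\e\#}(z')\big)\longrightarrow\frac{a(z,\zeta)a^\#(z',\zeta)}{z-z'}\Big(\frac1{\cH(z,\zeta)}-\frac1{\cH(z',\zeta)}\Big).
\end{equation}
For $z'=z$, the trace formula~\eqref{eq:trace} gives
\begin{equation}\label{eq:logder}
\int\frac{\cP_\zeta f(\mathrm{d}v)}{(z-v)^2}=-\partial_z\log\cH(z,\zeta).
\end{equation}

\paragraph{Points 1 and 2}
On the upper half-plane, the imaginary part of $-\log\cH(\cdot,\zeta)$ lies in $(0,\pi)$. By the Nevanlinna representation, the right-hand side of~\eqref{eq:logder} is thus equal to $\int(z-v)^{-2}\xi(v)\dd v$ for some function $0\leq\xi\leq1$. Stieltjes inversion gives $\cP_\zeta f=\xi\dd v$. This holds for every $\zeta$, so $0\leq f\leq1$.

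Recall that $\chi\leq0$ for $v<0$, that $\chi=0$ for $v>M$, and that $z\cH\to1$ as $z\to+\infty$. We integrate~\eqref{eq:logder} from $z>M$ to $+\infty$. Tonelli's theorem yields
\begin{equation}\label{eq:MK}
\log\big(z\cH(z,\zeta)\big)=\int\frac{\cP_\zeta\chi(v)}{z-v}\dd v .
\end{equation}
The left-hand side is $s_1z^{-1}+(s_2-s_1^2/2)z^{-2}+o(z^{-2})$ as $z\to+\infty$. Using monotone convergence on $\{v<0\}$ twice, we deduce that $\int\cP_\zeta\chi\dd v=s_1$, and then that $\int2v\,\cP_\zeta\chi\dd v=2s_2-s_1^2$. Both integrals converge absolutely. Since $\zeta$ is arbitrary,~\eqref{eq:fatou} gives $u=\int\chi\dd v$ and $\mu\geq q\dd x$.

Finally, $\int(f-\un_{v<u})\dd v=0$, so that $q-u^2=\int2(v-u)(f-\un_{v<u})\dd v$. The integrand is nonnegative, which proves~\eqref{eq:variance}.

\paragraph{Point 3}
Now $\chi$ is supported in $\{|v|\leq M\}$. By~\eqref{eq:MK}, $\cH(\cdot,0)$ is holomorphic outside $[-M,M]$, and the claims on $\sigma_0$ follow. Also, for fixed $z\in\Omega$, the function $1/\cH(z,\cdot)$ is bounded on $\D$, and its radial limits are given almost everywhere by~\eqref{eq:Hb}.

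Formula~\eqref{eq:half} for $z'=z$ and~\eqref{eq:trace} give
\[
-\partial_z\log a(z,\zeta)=\frac1z+\int\frac{\Pi\chi(\zeta,v)}{(z-v)^2}\dd v .
\]
As $\|zm^\e(z)-1\|=\|G(z)\Pi u^\e\|\leq M/(z-M)$ for $z>M$, we have $za\to1$ at $+\infty$. Hence $za=\exp\int\Pi\chi\,(z-v)^{-1}\dd v$, that is, $a=b\cH$ on $\T$. Then~\eqref{eq:defH} gives $\beta=bb^\#\cH$.

The products in~\eqref{eq:gram} are bounded in $L^1$, so they converge to the measure whose Poisson integral is the right-hand side of~\eqref{eq:full}. Since $a(z)$ and $a(\bar z')$ belong to $L^2_+$, this Poisson integral converges in $L^1(\T)$ as $|\zeta|\to1$. Its limit is the right-hand side of~\eqref{eq:gram}.
\end{proof}

\section{Time evolution and link with the Vlasov equation}\label{sec:dynamics}

In this section, $u^\e$ solves~\eqref{eq:pbo} with data as in Theorem~\ref{thm:main}, and $T>0$ is fixed. We write $F^\e=F[u^\e]$, and a prime denotes $\partial_x$.

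\subsection{Evolution of the Lax operator}

We use the Lax pair of the Benjamin-Ono equation in the following form~\cite{GK,GerardFormula}: for every smooth real function $w$,
\[
-T_{\partial_x(|D|w-w^2)}=\big[\,i(T_{|D|w}-T_w^2),\,D-T_w\big].
\]
We take $w=u^\e/\e$, rescale, and add $iL^2/\e$ to the first operator in the commutator. This gives
\begin{equation}\label{eq:lax}
-T_{\partial_x(\e|D|u^\e-(u^\e)^2)}=[B_0,L],\qquad B_0:=i\big(\e D^2-DT_{u^\e}-T_{u^\e}D+T_{|D|u^\e}\big).
\end{equation}
Write $c=c_++c_-$, with $c_+\in L^2_+$ and $c_-=\overline{c_+}$ smooth. We set
\[
Q:=T_{c_-}D+DT_{c_+},\qquad B:=B_0-iQ,\qquad Z:=[T_{c_-},T_{u^\e}]D .
\]
The operator $B$ is skew-symmetric on smooth functions. We denote the trace norm by $\|\cdot\|_1$.

\begin{lem}[Perturbed Lax equation]\label{lem:lax}
We have $\partial_tL=[B,L]+W$, where
\[
W=-T_{F^\e}-T_{c_-'}L-LT_{c_+'}-i(Z-Z^*),\qquad\|Z\|_1\leq C\|u^\e\|_{L^2}.
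\]
Moreover, $B1=-c_+'$ and
\begin{equation}\label{eq:SB}
[S^*,B]=i(2L+\e-T_c)S^*-\langle\cdot|1\rangle S^*c_+' .
\end{equation}
\end{lem}

\begin{proof}
From $[D,T_\phi]=T_{D\phi}$, we get
\[
[Q,D]=-T_{Dc_-}D-DT_{Dc_+},\qquad[Q,T_{u^\e}]=T_{cDu^\e}+Z-Z^* .
\]
Since $T_{u^\e Dc}=T_{Dc_-}T_{u^\e}+T_{u^\e}T_{Dc_+}$, it follows that
\[
T_{(cu^\e)'}=-i[Q,L]-T_{c_-'}L-LT_{c_+'}-i(Z-Z^*).
\]
Together with~\eqref{eq:lax}, this gives the formula for $\partial_tL=-T_{\partial_tu^\e}$. Next,
\begin{equation}\label{eq:Z}
Zh=\Pi\big(u^\e(\Id-\Pi)(c_-Dh)\big)=\sum_{l\geq1}\langle h|DS^{*l}c_+\rangle\,S^{*l}\Pi u^\e .
\end{equation}
This bounds $\|Z\|_1$, because $c$ is smooth. Finally, $B_01=0$, $Q1=Dc_+$ and $S^*BS=B+i(2L+\e-T_c)$. Multiplying the last identity by $S^*$ on the right gives~\eqref{eq:SB}.
\end{proof}

\begin{lem}[Global existence and uniform bounds]\label{lem:bounds}
The solution $u^\e$ is smooth and global. There is $M$, independent of $\e$, such that $\|u^\e(t)\|_{L^2}\leq M$ and $L(t)\geq-M$ on $[0,T]$.
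\end{lem}

\begin{proof}
The classical energy method gives a unique local solution, which remains smooth as long as its $H^2$ norm is bounded; see for instance~\cite{ABFS}. The additional linear terms obey the same energy estimates. The identity
\begin{equation}\label{eq:energy}
\frac{\mathrm{d}}{\mathrm{d}t}\|u^\e\|_{L^2}^2=\int_\T\big(2F^\e u^\e-c'(u^\e)^2\big)\dd x
\end{equation}
bounds $u^\e$ in $L^2$, and then $F^\e$ in $L^\infty$, uniformly in $\e$. The eigenvalue $\lambda_0$ is simple, so
\[
|\dot\lambda_0|=|\langle W\varphi_0|\varphi_0\rangle|\leq C(1+|\lambda_0|).
\]
At $t=0$, we have $|\lambda_0|\leq\|u_0^\e\|_{L^\infty}$. This gives the lower bound on $L$.

It remains to bound the Sobolev norms, with constants that may depend on $\e$. For $k\geq2$,
\begin{equation}\label{eq:Lk}
(\partial_t-B)L^k1=L^kc_+'+\sum_{j=0}^{k-1}L^jWL^{k-1-j}1 .
\end{equation}
Expand $L^k1$ and the right-hand side of~\eqref{eq:Lk}, noting that $(\Id-\Pi)c_-D\Pi$ in~\eqref{eq:Z} is a smoothing operator. Each term contains $p$ factors $u^\e$ carrying $d$ derivatives in total, with $p+d\leq k$. The other operations are bounded on every $L^r$, $1<r<\infty$. We estimate each factor in $L^{2p}$, use the Sobolev embedding, and interpolate between $L^2$ and $H^{k-1}$. For $p\geq1$, the $L^2$ norm of such a term is then at most $C(1+\|u^\e\|_{H^{k-1}})^\alpha$, with
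\[
\alpha=\frac{d+(p-1)/2}{k-1}\leq1,\qquad\text{and }\alpha<1\text{ if }p\geq2 .
\]
The only term of $L^k1$ with $p\leq1$ is $-(\e D)^{k-1}\Pi u^\e$. Hence $\|u^\e\|_{H^{k-1}}\leq C(1+\|L^k1\|)$. Since $B$ is skew-symmetric,~\eqref{eq:Lk} gives $\frac{\mathrm{d}}{\mathrm{d}t}\|L^k1\|^2\leq C(1+\|L^k1\|^2)$, and Gronwall's lemma concludes.
\end{proof}

\subsection{The kinetic equation}

\begin{prop}[Approximate Vlasov equation]\label{prop:kinetic}
Let $k\in\Z$, $z\geq M+1$ and $\Theta(x,v)=e^{-ikx}(z-v)^{-4}$. Uniformly on $[0,T]$,
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int\Theta\dd f^\e=\int\big((2v+c)\partial_x\Theta+(F^\e-vc')\partial_v\Theta\big)\dd f^\e+O(\e).
\]
\end{prop}

\begin{proof}
By conjugation, we may assume that $k\geq0$. Let $G=G(z)$ and $\phi=e^{-ikx}$. Then $\int\Theta\dd f^\e=\e\Tr(G^4S^{*k})$. The operators $G$ and $LG=\Id-zG$ are uniformly bounded, and $\e\Tr G^2\leq C$ by~\eqref{eq:mass}. Since $[G,S^*]=G[S^*,L]G$, identity~\eqref{eq:shift} yields
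\begin{equation}\label{eq:almost}
\|[G,S^*]\|_1\leq C .
\end{equation}
This is the form in which we use that the shift is almost diagonal in the eigenbasis. By Lemma~\ref{lem:lax},
\begin{equation}\label{eq:twoterms}
\frac{\mathrm{d}}{\mathrm{d}t}\Tr(G^4S^{*k})=\Tr\big(G^4[S^{*k},B]\big)-\sum_{j=1}^4\Tr\big(G^jWG^{5-j}S^{*k}\big).
\end{equation}
Indeed, $B$ has order two, so $BG^4$ and $G^4B$ are trace class, and the first term is obtained by computing their contributions in the basis $(\varphi_n)$.

\paragraph{Transport term}
By~\eqref{eq:SB}, the first term of~\eqref{eq:twoterms} is
\[
i\sum_{j=0}^{k-1}\Tr\big(G^4S^{*j}(2L+\e-T_c)S^{*(k-j)}\big)+O(1).
\]
We move $L$ to the left with~\eqref{eq:shift}. We move $T_c$ to the right, using that $[T_c,S^*]$ has rank at most one. As $\e\|G^4\|_1\leq C$, we obtain
\[
ik\Tr\big(2LG^4T_\phi-G^4T_{c\phi}\big)+O(1)=\frac1\e\int(2v+c)\,\partial_x\Theta\dd f^\e+O(1).
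\]

\paragraph{Force term}
The operator $Z-Z^*$ contributes $O(1)$. For the other parts of $W$, we use the cyclicity of the trace and~\eqref{eq:almost} to gather the functions of $L$. For instance,
\[
\Tr(G^jT_{F^\e}G^{5-j}S^{*k})=\Tr(G^{5-j}S^{*k}G^jT_{F^\e})=\Tr(G^5T_{\phi F^\e})+O(1).
\]
The terms containing $c_\pm'$ are identical, with one factor $G$ replaced by $LG$. The second term of~\eqref{eq:twoterms}, with its sign, is therefore
\[
4\Tr\big(G^5T_{\phi F^\e}+LG^5T_{\phi c'}\big)+O(1)=\frac1\e\int(F^\e-vc')\,\partial_v\Theta\dd f^\e+O(1).\qedhere
\]
\end{proof}

The following lemma adapts the classical stability argument for Vlasov equations~\cite{Dobrushin}.

\begin{lem}[Uniqueness]\label{lem:unique}
There is at most one Vlasov solution on $[0,T]$ with datum $u_0$.
\end{lem}

\begin{proof}
Let $u_1,u_2$ be two solutions, with flows $\Phi^1,\Phi^2$ and regions $\cD^1_t,\cD^2_t$. Choose $M$ such that both regions agree with $\{v<0\}$ for $|v|\geq M$. The map $\Xi=\Phi^2_t\circ(\Phi^1_t)^{-1}$ preserves area and sends $\cD^1_t$ to $\cD^2_t$. Let $d(t)$ be its largest displacement on $\T\times[-M,M]$. By Gronwall's lemma,
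\[
d(t)\leq C\int_0^t\|K*(u_1-u_2)(s)\|_{L^\infty}\dd s .
\]
Let $I$ be an arc and $\mathcal Q=I\times[-M,M]$. The sets $\mathcal Q$ and $\Xi(\mathcal Q)$ have the same area, so
\[
\Big|\int_I(u_1-u_2)(t)\dd x\Big|=\big||\cD^2_t\cap\Xi(\mathcal Q)|-|\cD^2_t\cap\mathcal Q|\big|\leq|\Xi(\mathcal Q)\setminus\mathcal Q|\leq Cd(t).
\]
Since $K$ has bounded variation, an integration by parts gives $\|K*w\|_{L^\infty}\leq C\sup_I|\int_Iw|$. Thus $d(t)\leq C\int_0^td(s)\dd s$. We conclude that $d=0$ and $u_1=u_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider any sequence $\e\to0$.

\paragraph{Compactness}
By Lemma~\ref{lem:bounds} and the equation, $\partial_tu^\e$ is bounded in $H^{-2}$. Along a subsequence, $u^\e(t)\rightharpoonup u(t)$ uniformly on $[0,T]$. The translates of $K$ form a compact subset of $L^2$, so $F^\e\to F[u]$ uniformly.

By Proposition~\ref{prop:kinetic}, we may also assume that $\int\Theta\dd f^\e(t)$ converges uniformly in $t$, for all $k$ and all rational $z\geq M+1$. By analyticity in $z$ and Stieltjes inversion, these limits determine any limit point of $f^\e(t)$. Hence, for every $t$, the sequence $(u^\e(t))$ is admissible with some limit $(u(t),f(t))$, and Proposition~\ref{prop:static} applies.

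At $t=0$, the strong convergence of the data gives $q\leq u_0^2$. By~\eqref{eq:variance}, $f(0)=\un_{v<u_0}$.

\paragraph{Identification of the limit}
We integrate Proposition~\ref{prop:kinetic} in time and pass to the limit. The resulting identity extends to $z\in\Omega$ by analyticity. Integrating it against $\bar\partial\tilde g$, we obtain it for the test functions $e^{-ikx}\partial_v^3g(v)$ with $g\in C_c^\infty(\R)$. Every element of $C_c^\infty(\R)$ agrees on $(-\infty,M+1]$ with such a function $\partial_v^3g$. Hence $f$ is a weak solution of~\eqref{eq:vlasov}.

The vector field in~\eqref{eq:vlasov} is divergence free, so $1-f\geq0$ solves the same transport equation. The $v$-component of the field is bounded by $C(1+|v|)$. Therefore $\iint\phi\,(1-f)\dd x\dd v$ is nonincreasing for every Lipschitz function $\phi(t,v)\geq0$, compactly supported in $v$, such that $\partial_t\phi+C(1+|v|)|\partial_v\phi|\leq0$. This finite speed of propagation shows that, after increasing $M$, we have $f=1$ for $v<-M$ on $[0,T]$.

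It follows that $|u|\leq M$, so that $F[u]$ is Lipschitz in $x$. Bounded weak solutions of the transport equation are then constant along the flow~\eqref{eq:char}. Thus $f(t)=\un_{\cD_t}$, and $u$ is a Vlasov solution. By Lemma~\ref{lem:unique}, the whole family converges. Since $T$ is arbitrary, this proves existence, uniqueness and point~1.

\paragraph{Limit of the square}
We test~\eqref{eq:vlasov} against a function of $v$ that is equal to $2v$ on $[-M,M]$. This gives
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int_\T q\dd x=\int_\T(2F[u]u-c'q)\dd x .
\]
Let $\eta(t):=\limsup\|u^\e(t)\|_{L^2}^2-\int q(t)$ along our sequence. By Proposition~\ref{prop:static}, every limit point of $(u^\e(t)^2-q(t))\dd x$ is a nonnegative measure of mass at most $\eta(t)$. We compare with~\eqref{eq:energy} and use Fatou's lemma, which gives
\[
0\leq\eta(t)\leq\|c'\|_{L^\infty}\int_0^t\eta(s)\dd s .
\]
Hence $\eta=0$, which proves point~2. Finally, $\|u^\e(t)-u(t)\|_{L^2}^2\to\int(q-u^2)$, and point~3 follows from~\eqref{eq:variance}.
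\end{proof}

\section{Multi-phase oscillations}\label{sec:waves}

We now assume that $u_0$ has bounded variation. We fix $t$ and drop it from the notation. From Section~\ref{sec:dynamics}, we only retain the following facts. The family $(u^\e)$ is admissible with limit $(u,f)$. For almost every $x$, $f(x,\cdot)$ is the indicator function of a set~\eqref{eq:bands}, with $|R_n|\leq M$. Lastly, $\|u^\e\|_{L^2}^2\to\int q$. Note that~\eqref{eq:Hb} becomes $\cH(z,x)=\cH_{R(x)}(z)$.

\subsection{A linear system for the multi-phase waves}

Given $R$, let $\bar R:=\sum_n(-1)^nR_n$. Expanding~\eqref{eq:HR} at infinity gives $\sum p_l=1$ and $\sum p_lR_{2l}=\bar R$. We define a square matrix $\mathsf O$ of size $J+1$ by
\[
\mathsf O_{0l}:=\sqrt{p_l},\qquad\mathsf O_{jl}:=\sqrt{\frac{p_l}{r_j}}\,\frac1{R_{2j-1}-R_{2l}},\qquad1\leq j\leq J,\quad0\leq l\leq J .
\]
Thus $N_{lj}=\mathsf O_{jl}e^{i\theta_j}$.

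\begin{lem}[Linear system]\label{lem:wave}
For every $\theta\in\T^J$, the matrix $\Id-N(\theta)$ is invertible. The system
\begin{equation}\label{eq:system}
(\mathsf O\xi)_0=1,\qquad(\mathsf O\xi)_j=e^{i\theta_j}\xi_j\quad(1\leq j\leq J)
\end{equation}
has a unique solution $\xi\in\C^{J+1}$, and
\begin{equation}\label{eq:Uxi}
U(R;\theta)=2\Re\sum_{l=0}^JR_{2l}\sqrt{p_l}\,\xi_l-\bar R .
\end{equation}
Moreover, $U\geq R_0$, and the average of $U$ over $\T^J$ is $\bar R$.
\end{lem}

\begin{proof}
We have $\cH_R(R_{2j-1})=0$ and
\begin{equation}\label{eq:rank}
\frac{\cH_R(z')-\cH_R(z)}{z-z'}=\sum_{l=0}^J\frac{p_l}{(z-R_{2l})(z'-R_{2l})} .
\end{equation}
Hence $\mathsf O$ is orthogonal and $N$ is a contraction. We also note that
\begin{equation}\label{eq:displacement}
R_{2l}\mathsf O_{jl}=R_{2j-1}\mathsf O_{jl}-r_j^{-1/2}\mathsf O_{0l},\qquad j\geq1 .
\end{equation}

Suppose that $Nw=w$ with $w\in\C^J$. Set $\xi=\mathsf O^T(0,e^{i\theta_1}w_1,\dots,e^{i\theta_J}w_J)$. Then $\xi_l=w_l$ for $l\geq1$, and $|\xi|=|w|$ forces $\xi_0=0$. By~\eqref{eq:displacement} and orthogonality, $\sum R_{2l}|\xi_l|^2=\sum R_{2j-1}|w_j|^2$. This means that $\sum\kappa_j|w_j|^2=0$, so $w=0$.

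Multiplying~\eqref{eq:system} by $\mathsf O^T$, we now see that its unique solution is
\[
\xi=\mathsf O^T(1,e^{i\theta_1}w_1,\dots,e^{i\theta_J}w_J),\qquad w:=(\Id-N)^{-1}(\sqrt{p_l})_{l\geq1}.
\]
By~\eqref{eq:displacement}, we have $\sum_lR_{2l}\sqrt{p_l}\,\xi_l=\bar R-\sum_jr_j^{-1/2}e^{i\theta_j}w_j$. On the other hand,
\begin{align*}
i\kappa\cdot\nabla_\theta\log\det(\Id-N)&=\Tr\big((\Id-N)^{-1}N\diag(\kappa_j)\big)\\
&=\Tr\Big((\Id-N)^{-1}\big(\diag(R_{2l})N-N\diag(R_{2j-1})\big)\Big).
\end{align*}
The matrix in the inner parentheses has entries $-\sqrt{p_l}\,r_j^{-1/2}e^{i\theta_j}$. The trace is therefore $-\sum_jr_j^{-1/2}e^{i\theta_j}w_j$, which proves~\eqref{eq:Uxi}.

Since $\bar R=R_0+\sum\kappa_j$, the first line also gives
\[
U=R_0+\Re\Tr\big((\Id+N)(\Id-N)^{-1}\diag(\kappa_j)\big)\geq R_0 .
\]
Finally, the spectrum of $\Id-N$ lies in the open right half-plane. Thus $\log\det(\Id-N)$ has a smooth single-valued branch on $\T^J$, and its derivatives have mean zero.
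\end{proof}

\subsection{Reduction to finitely many functions}

By Lusin's theorem, almost all of $\T$ is covered by countably many compact sets $E$ with the following properties.
\begin{itemize}
\item On $E$, the integer $J$ is constant, and the functions $R_n$ are continuous, with values in pairwise disjoint compact intervals $I_n$.
\item The map $x\mapsto\chi_-(x,\cdot)$ is continuous from $E$ to $L^2(-M,M)$. In particular, $b(z,\cdot)$ is continuous and does not vanish on $E$.
\item The identities $u=\bar R$ and $\beta=bb^\#\cH_R$ hold at every point of $E$.
\end{itemize}
We fix such a set $E$.

\begin{lem}[Finite-dimensional reduction]\label{lem:reduction}
There are functions $\psi^\e_0,\dots,\psi^\e_J$, bounded in $L^2(E)$, such that for every $z\in\Omega$,
\begin{equation}\label{eq:reduction}
m^\e(z)=b(z)\sum_{l=0}^J\frac{\psi^\e_l}{z-R_{2l}}+o(1)\quad\text{in }L^2(E).
\end{equation}
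Moreover, in $L^2(E)$,
\begin{equation}\label{eq:recover}
\sum_l\psi_l^\e=1+o(1),\qquad u^\e=2\Re\sum_lR_{2l}\psi_l^\e-\bar R+o(1).
\end{equation}
\end{lem}

\begin{proof}
Fix distinct points $z_0,\dots,z_J\in\Omega$. The Cauchy matrix $((z_i-R_{2l})^{-1})_{i,l}$ has an inverse that is continuous on $E$. We define the $\psi^\e_l$ by requiring that~\eqref{eq:reduction} holds without error at these points.

Let $z_{J+1}=z$. The error in~\eqref{eq:reduction} is then $b(z)\sum_{i=0}^{J+1}d_i\,m^\e(z_i)/b(z_i)$, where $d_{J+1}=1$, the $d_i$ are continuous on $E$, and
\[
\sum_{i=0}^{J+1}\frac{d_i}{z_i-R_{2l}}=0\qquad\text{for }0\leq l\leq J .
\]
We extend the functions $d_i/b(z_i)$ continuously to $\T$. By~\eqref{eq:gram}, the positive measures $|\sum_id_i\,m^\e(z_i)/b(z_i)|^2\dd x$ converge weakly to an absolutely continuous measure. By~\eqref{eq:rank}, its density on $E$ is
\[
\sum_lp_l\Big|\sum_i\frac{d_i}{z_i-R_{2l}}\Big|^2=0 .
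\]
Since $E$ is closed, the mass that these measures give to $E$ tends to zero. This proves~\eqref{eq:reduction}.

Now let $z\geq2M$ be real. We have
\[
zm^\e(z)=1+\frac{\Pi u^\e}z+\frac{L^2G(z)1}z,\qquad\|L^2G(z)1\|^2=\int\frac{v^4}{(z-v)^2}\dd\sigma_0^\e .
\]
The second moment of $\sigma_0^\e$ is $\|\Pi u^\e\|^2=\frac12\|u^\e\|^2+\frac12(\int u^\e)^2$, and it converges to that of $\sigma_0$. Hence $v^2$ is uniformly integrable for these measures. As $\sigma_0$ is supported in $[-M,M]$, we get $\limsup\|L^2G(z)1\|\leq C/z$.

Uniformly on $E$, we also have $b(z)=1-u_-/z+O(z^{-2})$, where $u_-=(\Id-\Pi)u$. Let $w_0=\sum\psi^\e_l$ and $w_1=\sum R_{2l}\psi^\e_l$. Expanding~\eqref{eq:reduction} gives
\[
\limsup_{\e\to0}\Big\|w_0-1+\frac1z\big(w_1-u_-w_0-\Pi u^\e\big)\Big\|_{L^2(E)}\leq\frac C{z^2}.
\]
Letting $z\to+\infty$, we obtain first $w_0=1+o(1)$, and then $w_1=u_-+\Pi u^\e+o(1)$. It remains to note that $2\Re(u_-+\Pi u^\e)=u+u^\e+\int(u^\e-u)$.
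\end{proof}

\subsection{Matching the two ends of a band}

Fix $Y>0$. For $(x,y)\in E\times[-Y,Y]$, we set
\[
\xi^\e_l(x,y):=\frac{\psi^\e_l(x+\e y)}{\sqrt{p_l(x)}}\quad\text{if }x+\e y\in E,\qquad\xi^\e_l(x,y):=0\quad\text{otherwise}.
\]
Translations are continuous in $L^1$, so the second case occurs on a set whose measure tends to zero. From now on, $R$, $p$, $\kappa$ and $\mathsf O$ are evaluated at $x$. We need an elementary lemma.

\begin{lem}[Rank-one kernels]\label{lem:rankone}
Let $\alpha,\tilde\alpha\in L^1(-Y,Y)$, and let $\delta$ be the $L^1$ norm of $\alpha(y)\overline{\alpha(y')}-\tilde\alpha(y)\overline{\tilde\alpha(y')}$. There is $\theta\in\T$, depending measurably on $(\alpha,\tilde\alpha)$, such that $\|\tilde\alpha-e^{i\theta}\alpha\|_{L^1}\leq3\sqrt\delta$.
\end{lem}

\begin{proof}
Let $A$ and $\tilde A$ be the $L^1$ norms of $\alpha$ and $\tilde\alpha$. By symmetry, we assume that $\tilde A\geq A$. If $\tilde A\leq\sqrt\delta$, we take $\theta=0$. Otherwise, $\tilde A^2-A^2\leq\delta$ gives $\tilde A-A\leq\sqrt\delta$. We integrate the kernel against $\tilde\alpha(y')/|\tilde\alpha(y')|$ on $\{\tilde\alpha\neq0\}$ and divide by $\tilde A$. This yields $\rho\in\C$ such that $\|\tilde\alpha-\rho\alpha\|_{L^1}\leq\sqrt\delta$. Then $\big||\rho|-1\big|A\leq2\sqrt\delta$, and we take $\theta=\arg\rho$.
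\end{proof}

\begin{prop}[Band relation]\label{prop:band}
For $1\leq j\leq J$, there are measurable functions $\theta_j^\e:E\to\T$ such that
\[
(\mathsf O\xi^\e)_j=e^{i(\theta_j^\e(x)+\kappa_jy)}\,\xi_j^\e+o(1)\quad\text{in }L^1(E\times[-Y,Y]).
\]
\end{prop}

\begin{proof}
Choose $g\in C_c^\infty(\R)$ equal to $1$ near the convex hull of $I_{2j-1}\cup I_{2j}$, and supported in a compact interval that meets no other $I_n$. By~\eqref{eq:bands}, the support of $g'$ has a compact neighborhood $V$ such that $f=0$ on $E\times V$. As $E\times V$ is compact,
\begin{equation}\label{eq:gap}
f^\e(E\times V)\to0 .
\end{equation}

\paragraph{An off-diagonal trace formula}
Let $s\in\R$ and $v_n=-\lambda_n$. We multiply~\eqref{eq:schur} by $e^{izs}$, apply~\eqref{eq:HS}, and write the integral kernels of both sides:
\begin{multline*}
\sum_n\big(g(v_n)-e^{i(x_1-x_2-\e s)}g(v_n-\e)\big)e^{iv_ns}\varphi_n(x_1)\overline{\varphi_n(x_2)}\\
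=-\frac1\pi\int_\C\bar\partial\tilde g(z)\,e^{izs}\,\frac{m^\e(z,x_1)\,m^{\e\#}(z,x_2)}{\beta^\e(z)}\dd^2z .
\end{multline*}
Since $|\Im\beta^\e(z)|=|\Im z|\,\|m^\e(z)\|^2$, we have
\begin{equation}\label{eq:domination}
\frac{\|m^\e(z)\|\,\|m^\e(\bar z)\|}{|\beta^\e(z)|}\leq\frac1{|\Im z|}.
\end{equation}
For fixed $\e$ and bounded $z$, the equation $(L+z)m^\e=1$ shows that $\|m^\e\|$ is bounded below and that $\|m^\e\|_{H^1}\leq C_\e\|m^\e\|$. Both sides of the kernel identity are thus continuous, and it holds for all $(x_1,x_2,s)$.

We choose $x_1=x+\e y$, $x_2=x+\e y'$ and $s=y-y'$, so that $e^{i(x_1-x_2-\e s)}=1$. We estimate both sides in $L^1(\Sigma_\e)$, where
\[
\Sigma_\e:=\{(x,y,y')\in E\times[-Y,Y]^2\mid x_1,x_2\in E\}.
\]

\paragraph{Left-hand side}
For small $\e$, we have $|g(v_n)-g(v_n-\e)|\leq C\e\un_V(v_n)$. The left-hand side is therefore bounded by
\[
C\e\sum_{v_n\in V}\big(|\varphi_n(x_1)|^2+|\varphi_n(x_2)|^2\big).
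\]
By~\eqref{eq:gap}, it tends to zero in $L^1(\Sigma_\e)$.

\paragraph{Right-hand side}
Let
\[
\omega(z,y):=\sum_{l=0}^J\frac{\sqrt{p_l}\,\xi^\e_l(x,y)}{z-R_{2l}} .
\]
Fix a nonreal $z$. We use~\eqref{eq:reduction}, the uniform continuity of $b(z,\cdot)$ and $R$ on $E$, and $\beta^\e\to bb^\#\cH_R$. This gives
\[
\frac{m^\e(z,x_1)\,m^{\e\#}(z,x_2)}{\beta^\e(z)}=\frac{\omega(z,y)\,\omega^\#(z,y')}{\cH_R(z)}+o(1)\quad\text{in }L^1(\Sigma_\e).
\]
By~\eqref{eq:domination}, the norm of the left-hand side is $O(1/|\Im z|)$. The norm of the main term on the right is bounded on the support of $\bar\partial\tilde g$, which stays away from the intervals $I_n$. By dominated convergence, we may substitute this term in the integral.

It is a rational function of $z$, with at most simple poles at the points $R_n$. Its residues at $R_{2j}$ and $R_{2j-1}$ are respectively
\[
\xi_j^\e(y)\overline{\xi_j^\e(y')}\qquad\text{and}\qquad-(\mathsf O\xi^\e)_j(y)\overline{(\mathsf O\xi^\e)_j(y')} .
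\]
The function $g$ equals $1$ at these two poles and vanishes at the others. Set $\alpha=e^{iR_{2j}y}\xi_j^\e$ and $\tilde\alpha=e^{iR_{2j-1}y}(\mathsf O\xi^\e)_j$. By~\eqref{eq:HS}, we have proved that
\[
\alpha(y)\overline{\alpha(y')}-\tilde\alpha(y)\overline{\tilde\alpha(y')}\to0\quad\text{in }L^1(E\times[-Y,Y]^2),
\]
since this expression vanishes outside $\Sigma_\e$. We apply Lemma~\ref{lem:rankone} for each $x$, and then the Cauchy-Schwarz inequality in $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waves}]
Let $\Delta^\e(x)$ be the minimum in the statement, and let $E$ be as above. By~\eqref{eq:recover} and Proposition~\ref{prop:band}, the vector $\xi^\e(x,y)$ solves~\eqref{eq:system} with the phases $\theta^\e(x)+\kappa y$, up to an error $o(1)$ in $L^1(E\times[-Y,Y])$. By Lemma~\ref{lem:wave} and compactness, the inverse of this system is bounded uniformly on $E\times\T^J$. Hence $\xi^\e$ differs from the exact solution by $o(1)$. The second identity in~\eqref{eq:recover} and formula~\eqref{eq:Uxi} now give
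\[
u^\e(x+\e y)=U\big(R(x);\theta^\e(x)+\kappa(x)y\big)+o(1)\quad\text{in }L^1(E\times[-Y,Y]).
\]
Here the set where $x+\e y\notin E$ is negligible, because $u^\e$ is bounded in $L^2$. Thus $\Delta^\e\to0$ in $L^1(E)$.

By Lemma~\ref{lem:wave}, the average of $|U|$ over $\T^J$ is at most $3M$. Therefore
\[
\Delta^\e(x)\leq\int_{-Y}^Y|u^\e(x+\e y)|\dd y+6MY,
\]
and $\Delta^\e$ is bounded in $L^2(\T)$. Finitely many sets $E$ cover $\T$ up to a set of arbitrarily small measure, so $\Delta^\e\to0$ in $L^1(\T)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:young}]
Let $\phi$ be bounded and vanish outside $A_t$. Translations are continuous in $L^1$, so for fixed $Y$,
\[
\int_\T\phi\,\Psi(u^\e)\dd x=\int_\T\frac{\phi(x)}{2Y}\int_{-Y}^Y\Psi(u^\e(x+\e y))\dd y\dd x+o(1).
\]
By Theorem~\ref{thm:waves}, we may replace $u^\e(x+\e y)$ by $U(R(x);\theta+\kappa(x)y)$, with $\theta$ depending on $x$ and $\e$. For $x\in A_t$, Weyl's equidistribution theorem shows that the average in $y$ tends to the average over $\T^J$ as $Y\to\infty$, uniformly in $\theta$. We let $\e\to0$, then $Y\to\infty$, and conclude by dominated convergence.
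\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFS} L.~Abdelouhab, J.~L. Bona, M.~Felland and J.-C. Saut. Nonlocal models for nonlinear, dispersive waves. \emph{Physica D} 40 (1989).

\bibitem{BMR} S.~Benzoni-Gavage, C.~Mietka and L.~M. Rodrigues. Modulated equations of Hamiltonian PDEs and dispersive shocks. \emph{Nonlinearity} 34 (2021). arXiv:1911.10067.

\bibitem{BGGM} E.~Blackstone, L.~Gassot, P.~G\'erard and P.~D. Miller. The Benjamin-Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves. \emph{Comm. Pure Appl. Math.}, e70044. arXiv:2410.17405.

\bibitem{Brenier} Y.~Brenier. Averaged multivalued solutions for scalar conservation laws. \emph{SIAM J. Numer. Anal.} 21 (1984).

\bibitem{BKMC} V.~B. Bulchandani, M.~Kulkarni, J.~E. Moore and X.~Cao. Quasiparticle kinetic theory for Calogero models. \emph{J. Phys. A} 54 (2021). arXiv:2107.06157.

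\bibitem{Chen} X.~Chen. Explicit formula for the Benjamin-Ono equation with square integrable and real valued initial data and applications to the zero dispersion limit. \emph{Pure Appl. Anal.} 7 (2025).

\bibitem{DVZ} P.~Deift, S.~Venakides and X.~Zhou. New results in small dispersion KdV by an extension of the steepest descent method for Riemann-Hilbert problems. \emph{Int. Math. Res. Not.} (1997).

\bibitem{DK} S.~Yu. Dobrokhotov and I.~M. Krichever. Multi-phase solutions of the Benjamin-Ono equation and their averaging. \emph{Math. Notes} 49 (1991).

\bibitem{Dobrushin} R.~L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13 (1979).

\bibitem{El} G.~A. El. Resolution of a shock in hyperbolic systems modified by weak dispersion. \emph{Chaos} 15 (2005).

\bibitem{EL} A.~Esfahani and S.~Levandosky. Solitary waves of the rotation-generalized Benjamin-Ono equation. \emph{Discrete Contin. Dyn. Syst.} 33 (2013).

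\bibitem{Gassot} L.~Gassot. Zero-dispersion limit for the Benjamin-Ono equation on the torus with single well initial data. arXiv:2111.06800. Published, with ``bell shaped'' in the title, in \emph{Comm. Math. Phys.} 401 (2023).

\bibitem{Gassot2} L.~Gassot. Lax eigenvalues in the zero-dispersion limit for the Benjamin-Ono equation on the torus. \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{GGM} L.~Gassot, P.~G\'erard and P.~D. Miller. An explicit formula for the solution of the Benjamin-Ono equation and its applications. arXiv:2610.00770.

\bibitem{GL} L.~Gassot and T.~Laurens. Global well-posedness for the ILW equation in $H^s(\T)$ for $s>-\frac12$. arXiv:2506.05149.

\bibitem{GerardFormula} P.~G\'erard. An explicit formula for the Benjamin-Ono equation. \emph{Tunis. J. Math.} 5 (2023).

\bibitem{GerardZD} P.~G\'erard. The zero dispersion limit for the Benjamin-Ono equation on the line. \emph{C. R. Math.} 362 (2024).

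\bibitem{GH} P.~G\'erard and J.~He. An explicit formula for the Benjamin-Ono hierarchy with applications to traveling waves and zero-dispersion limits. arXiv:2604.20464.

\bibitem{GK} P.~G\'erard and T.~Kappeler. On the integrability of the Benjamin-Ono equation on the torus. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{Grimshaw} R.~Grimshaw. Evolution equations for weakly nonlinear, long internal waves in a rotating fluid. \emph{Stud. Appl. Math.} 73 (1985).

\bibitem{Kamchatnov} A.~M. Kamchatnov. On Whitham theory for perturbed integrable equations. \emph{Physica D} 188 (2004).

\bibitem{KLV} R.~Killip, T.~Laurens and M.~Vi\c{s}an. Sharp well-posedness for the Benjamin-Ono equation. \emph{Invent. Math.} 236 (2024).

\bibitem{LL} P.~D. Lax and C.~D. Levermore. The small dispersion limit of the Korteweg-de Vries equation I, II, III. \emph{Comm. Pure Appl. Math.} 36 (1983).

\bibitem{Maehlen} O.~M\ae hlen. The zero-dispersion limit for the Benjamin-Ono equation on the circle. arXiv:2509.14134.

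\bibitem{MX} P.~D. Miller and Z.~Xu. On the zero-dispersion limit of the Benjamin-Ono Cauchy problem for positive initial data. \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{Mitchell} M.~D. Mitchell. The small-dispersion limit of the intermediate long wave equation via semiclassical soliton ensembles. arXiv:2602.03063.

\bibitem{Moll} A.~Moll. Finite gap conditions and small dispersion asymptotics for the classical periodic Benjamin-Ono equation. \emph{Quart. Appl. Math.} 78 (2020).

\bibitem{PS} A.~Porter and N.~F. Smyth. Modelling the morning glory of the Gulf of Carpentaria. \emph{J. Fluid Mech.} 454 (2002).

\end{thebibliography}

\end{document}
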